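\documentclass[12pt]{amsart}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\G}{\mathcal G}
\newcommand{\cv}{\overline{cv}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Sharp length counting for automorphisms of free groups]
{Geodesic currents and sharp length counting for automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Francaviglia proved that only finitely many outer automorphisms of a free
group of rank $k$ have length (generic stretching factor) at most $M$. We
show that for $k\geq3$ their number is $M(2k-3)^{kM}$ up to a bounded
factor. We also find the exact exponential growth rate when the uniform
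current is replaced by any filling current, and the exact exponential
growth rate of the orbit of any conjugacy class. The last result answers a
question of Puder and Wu and proves a conjecture of Olive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper counts the automorphisms of a free group $F$ of rank $k$ by
their length. Once a basis is fixed, the \emph{length} $L(\Phi)$ of
$\Phi\in\Aut(F)$ is its generic stretching factor \cite{KKS}: the factor by
which $\Phi$ multiplies the cyclically reduced length of a long random
word. It depends only on the outer class of $\Phi$. Francaviglia's length
compactness theorem \cite{Fra} says that
$$N(M)=\#\{[\Phi]\in\Out(F): L(\Phi)\leq M\}$$
is finite for every $M$. We determine its order of magnitude.

\begin{teo}[Length counting theorem]\label{tA}
For each $k\geq3$ there is a constant $C$ such that, for all $M\geq1$,
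$$C^{-1}M(2k-3)^{kM}\leq N(M)\leq CM(2k-3)^{kM}.$$
\end{teo}

The lower bound comes from the automorphisms that send one generator $a$ to
$uav^{-1}$, where $u$ and $v$ are words in the other generators, and fix
the rest. Thus the theorem says that these make up a definite proportion of
all outer automorphisms of length at most $M$.

The length of $\Phi$ is the length of the image of the uniform current, and
one can start from another geodesic current $\eta$, or from a conjugacy
class. Set
\begin{align*}
N_\eta(M)&=\#\{[\Phi]\in\Out(F):L(\Phi\eta)\leq M\},\\
N_w(n)&=\#\{[\Phi(w)]:\Phi\in\Aut(F),\ \|\Phi(w)\|\leq n\}.
\end{align*}
The growth of these functions is governed by the one-edge free splittings
$S$ of $F$. We write $r(S)$ for the largest rank of a vertex group of $S$,
and $\langle S,\eta\rangle$ and $\|w\|_S$ for the intersection number and
the translation length (see Section~\ref{s3}).

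\begin{teo}\label{tB}
Let $k\geq2$ and let $\eta$ be a filling current, for instance any current
of full support. Then
$$\lim_{M\to\infty}\frac{\log N_\eta(M)}{M}=h(\eta):=
\sup_S\frac{\log(2r(S)-1)}{\langle S,\eta\rangle}<\infty .$$
\end{teo}

\begin{teo}\label{tC}
Let $k\geq 2$. For every non-trivial $w\in F$,
$$\lim_{n\to\infty}\frac{\log N_w(n)}{n}=h(w):=
\max_{\|w\|_S>0}\frac{\log(2r(S)-1)}{\|w\|_S}.$$
\end{teo}

Here is how these results compare with earlier work. Kapovich and Lustig
extended length compactness to all currents of full support \cite{KL10}.
They later proved that $L(\Phi)$ is comparable to the extremal stretching
factor of $\Phi$, with a similar statement for filling currents
\cite{KL15}. This bounds $N(M)$ by an exponential with an unspecified base;
as far as we know, the true base had not been determined. For mapping class
groups the corresponding count is polynomial, and its asymptotics are due
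to Rafi and Souto \cite{RS}.

Puder and Wu \cite{PW} treated $N_w$ for primitive $w$, where the growth
rate is $2k-3$, and asked about the other orbits \cite[Question~5.4]{PW}.
They conjectured the rate $(2k-3)^{1/\mu(w)}$, where $\mu(w)$ is the least
positive number of occurrences of a generator in a cyclic word of the
orbit. Olive \cite{Oli} has recently shown that $a^3b^3c^3$ is a
counterexample. He proved the lower bound of Theorem~\ref{tC}, phrased in
terms of Whitehead graphs, and conjectured that it is exact
\cite[Conjecture~4.12]{Oli}. Our contribution to Theorem~\ref{tC} is the
upper bound. It has the following consequences. The first is the other half
of the conjecture of Puder and Wu (see \cite[Problem~1.5]{Oli}), and the
second includes \cite[Conjecture~5.5]{Oli}.

\begin{cor}\label{cD}
\emph{(a)} If $w$ is neither trivial nor primitive, its $\Aut(F)$-orbit
contains $(2k-1)^{n/2+o(n)}$ elements of length at most $n$.

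\emph{(b)} The formula $h(w)=\log(2k-3)/\mu(w)$ holds whenever $w\neq1$
lies in a proper free factor. For a random cyclically reduced word $w$, it
holds with probability tending to one as $\|w\|\to\infty$.
\end{cor}

The main idea is to separate the cancellation in $\Phi(w)$ from the letters
that survive it. The cancellation turns a rose into a graph, and only
polynomially many graphs arise, however large $\Phi$ is. All the
exponential growth therefore comes from the ways of labelling a given
graph, which we count by undoing Stallings folds \cite{Sta}. The polynomial
bound uses the transmission move for interval pairings of Agol, Hass and
Thurston \cite{AHT}, a relative of the Makanin--Rips process. We pass from
words to currents by the compactness argument of Kapovich and Lustig.

\begin{remark}
Theorems~\ref{tB} and~\ref{tC} give the exponential rate only. We also do
not decide whether $N_\eta$ can be everywhere finite for a current $\eta$
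that does not fill.
\end{remark}

\section{Notation}\label{s2}

The following conventions hold throughout.
\begin{itemize}
\item $\Sigma$ is a basis of $F$, $A=\Sigma\cup\Sigma^{-1}$, and
$q=2k-3$. For $a\in\Sigma$, $F_a$ is the subgroup generated by
$\Sigma\setminus\{a\}$. We write $|g|$, $\|g\|$ and $[g]$ for the length,
the cyclically reduced length and the conjugacy class of $g$. Conjugacy
classes are identified with cyclic words.
\item A \emph{current} is a locally finite $F$-invariant Borel measure on
the space of oriented geodesic lines of the Cayley graph. Averaging over
the two orientations changes no length, so we take currents to be invariant
under reversal. For a reduced word $y$, $\eta(y)$ is the mass of the lines
containing a given segment labelled $y$. The length of $\eta$ is
$L(\eta)=\sum_{a\in A}\eta(a)$.
\item The \emph{uniform current} is given by
$\eta_A(y)=1/(2k(2k-1)^{|y|-1})$, and $L(\Phi)=L(\Phi\eta_A)$. The
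\emph{counting current} $\eta_w$ assigns to $y$ half the number of
occurrences of $y^{\pm1}$ in the cyclic word $w$, so that
$L(\Phi\eta_w)=\|\Phi(w)\|$.
\item Graphs are finite, and $|\Gamma|$ is the number of unoriented edges.
A \emph{branch vertex} is a vertex of degree at least three; these cut a
graph into \emph{arcs}. A \emph{loop} is a single edge with equal
endpoints. We write $\Gamma\setminus e$ for $\Gamma$ minus the open edge
$e$. The rose with one loop for each element of $\Sigma$ is $R$.
\end{itemize}

\section{Definitions and preliminary facts}\label{s3}

We first discuss splittings and their intersection with currents, and then
labelled graphs.

\begin{defi}[Splittings]
A \emph{splitting} is the Bass--Serre tree $S$, with edges of length one,
either of a free product $F=B*B'$ of non-trivial groups (the
\emph{separating} case) or of an HNN extension $F=B*\langle t\rangle$ with
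vertex group $B$ and trivial edge group (the \emph{non-separating} case).
We set $\theta(S)=\log(2r(S)-1)$. For $a\in\Sigma$, the \emph{standard}
splitting $S_a$ is the HNN extension with $B=F_a$ and $t=a$.
\end{defi}

Thus $\|g\|_{S_a}$ counts the letters $a^{\pm1}$ in the cyclic word $g$,
and $\mu(w)$ is the least positive value of $\|w\|_S$ with $S$
non-separating. Since $k/2\leq r(S)\leq k-1$ and $(k-1)^2\geq q$, any three
splittings satisfy
\begin{equation}\label{e_tri}
\theta(S)\leq\log q\leq\theta(S')+\theta(S'').
\end{equation}

Let $\Gamma$ be a connected graph of rank $k$ with no vertex of degree one.
For an edge $e$, let $r(e)$ be the largest rank of a component of
$\Gamma\setminus e$, and put $\theta(e)=\log(2r(e)-1)$. If $\pi_1\Gamma$ is
identified with $F$, collapsing all the other edges gives a splitting $S_e$
with $r(S_e)=r(e)$. The immersed closed path representing $w$ crosses $e$
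exactly $\|w\|_{S_e}$ times.

Let $\cv$ be the closure of unprojectivised Outer space. It contains all
splittings and, for each $\Phi$, a tree $T_\Phi$ with translation lengths
$\|\Phi(g)\|$. We use these known facts.
\begin{itemize}
\item The projectivisation of $\cv$ is compact \cite{CM}, and the multiples
of counting currents are dense among currents \cite{Kap}.
\item There is a continuous pairing $\langle T,\eta\rangle$ between $\cv$
and currents, homogeneous in $T$ and linear in $\eta$, with
$\langle T,\eta_w\rangle=\|w\|_T$ \cite[Theorem~A]{KL09}. In particular
$L(\Phi\eta)=\langle T_\Phi,\eta\rangle$.
\item A current $\eta$ is called \emph{filling} if
$\langle T,\eta\rangle>0$ for all $T\in\cv$. Currents of full support, such
as $\eta_A$, are filling \cite[Corollary~1.6]{KL10}.
\end{itemize}

\begin{lemma}\label{l_app}
Let $\eta$ be filling and $0<\eps<1$. If $\lambda\eta_w$ is close enough to
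$\eta$, then
$$(1-\eps)\langle T,\eta\rangle\leq\lambda\|w\|_T\leq
(1+\eps)\langle T,\eta\rangle\qquad\text{for all }T\in\cv.$$
Moreover, $w$ lies in no proper free factor, and $[w]$ has finite
stabiliser in $\Out(F)$.
\end{lemma}
\begin{proof}
The ratio $\langle T,\eta'\rangle/\langle T,\eta\rangle$ is continuous in
$\eta'$ and in the projective class of $T$, which ranges over a compact
space. This gives the inequalities. Hence $w$ is elliptic in no splitting,
and lies in no proper free factor. By compactness again,
$\|g\|_T/\|w\|_T$ is bounded for each $g$. So every $\|\Phi(g)\|$ is
bounded on the stabiliser of $[w]$, and a set of outer automorphisms with
this property is finite \cite[Lemma~4.10]{Fra}.
\end{proof}

\begin{lemma}\label{l_gap}
We have $\langle S_a,\eta_A\rangle=1/k$, while
$\langle S,\eta_A\rangle\geq\frac{4k-4}{2k-1}\cdot\frac1k$ for every
non-standard splitting $S$.
\end{lemma}
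\begin{proof}
Write $S=S_e$. A lift of $e$ to the universal cover divides $\partial F$
into two non-empty clopen sets $U$ and $U'$. The number
$\langle S,\eta\rangle$ is the mass of the lines with one end in each: this
is clear for counting currents and follows in general by continuity.

Let $Z$ be a smallest finite non-empty subtree of the Cayley graph such
that each branch hanging from $Z$ has all its ends in $U$ or all in $U'$.
The lines which reach a vertex along one given edge and leave along another
have $\eta_A$-mass $\kappa=1/(2k(2k-1))$. If $Z$ is not a vertex, it has at
least two leaves. By minimality, branches of both kinds hang from each
leaf, and the lines joining them have mass at least $2(2k-2)\kappa$. The
total is at least $4(2k-2)\kappa$, which is the stated bound.

If $Z$ is a vertex and $j$ of its branches end in $U$, the mass is
$2j(2k-j)\kappa$. This is at least $4(2k-2)\kappa$ unless $j=1$ or
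$j=2k-1$. In these two cases the mass is $1/k$ and the partition comes from
an edge of the Cayley graph. Then $S$ has the length function of some
$S_a$, so $S=S_a$.
\end{proof}

\begin{defi}[Labelled graphs]
A \emph{labelling} of $\Gamma$ is a map $\Gamma\to R$ taking edges to
edges; it attaches a letter of $A$ to each oriented edge. It is
\emph{tight} if the edges issuing from each vertex carry at least two
different letters. We denote by $\G$ the set of isomorphism classes of
graphs with a tight labelling that is a homotopy equivalence.
\end{defi}

A graph in $\G$ has no vertex of degree one, and its arcs carry reduced
words. It has at most $3k$ arcs, and at most $6k$ oriented edges issue from
its branch vertices. In particular the underlying graph has at most $(6k)!$
automorphisms.

A \emph{fold} identifies two edges with the same initial vertex and the
same letter. If the labelling is $\pi_1$-injective, their terminal vertices
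differ and the fold is a homotopy equivalence. Folding as long as possible
yields an immersion, which is the identity of $R$ if the labelling was a
homotopy equivalence \cite{Sta}. One familiar consequence is:
\begin{equation}\label{e_basis}
\text{if $(\Sigma\setminus\{a\})\cup\{y\}$ is a basis, then }
y\in F_a\,a^{\pm1}F_a .
\end{equation}

\begin{lemma}\label{l_fold}
Let $\Gamma\to\Gamma'$ be a fold with $\Gamma\in\G$. Then $\Gamma'\in\G$,
the new edge ends at a branch vertex, and $r(e)$ is unchanged for each edge
$e$ not involved in the fold. Each $\Gamma'$ arises in this way from at
most $c_0=c_0(k)$ elements of $\G$.
\end{lemma}
\begin{proof}
Tightness passes to quotients. The two terminal vertices have degree at
least two, so their common image has degree at least three. The map
$\Gamma\setminus e\to\Gamma'\setminus e$ is again a fold, hence a homotopy
equivalence. Finally, $\Gamma$ is determined by the new edge and a
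partition of the other edges at its terminal vertex, so
$c_0=6k\cdot2^{2k}$ will do.
\end{proof}

\begin{defi}[Slides]
Let $\Gamma\in\G$. Let $\alpha e$ be a reduced path contained in an arc,
where $\alpha$ has length $m\geq1$ and $e$ is an edge. Let $\beta$ be a
path with the same origin and label as $\alpha$, which crosses no edge of
$\alpha e$. The sequence of $m$ folds identifying $\alpha$ with $\beta$ is
a \emph{slide of length $m$}.
\end{defi}

The path $\beta$ is reduced, because its label is. The effect of the slide
is to delete $\alpha$ and to attach $e$ at the end of $\beta$.

\section{Proofs of the main results}\label{s4}

\begin{proof}[Outline of the proof of Theorem~\ref{tA}]
There are four steps. The first two also give Theorems~\ref{tB}
and~\ref{tC}, as we show in Section~\ref{s5}.

\smallskip\noindent\emph{Step 1.} For fixed $w$, the cyclic word $\Phi(w)$
is read along a path in a labelled graph which, without its labels, belongs
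to a list of polynomial size (Proposition~\ref{p_shape}).

\smallskip\noindent\emph{Step 2.} Large graphs in $\G$ admit long slides,
and a slide can be undone in a controlled number of ways. This bounds the
number of labellings (Proposition~\ref{p_sum}, Lemmas~\ref{l_P}
and~\ref{l_Q}).

\smallskip\noindent\emph{Step 3.} We take for $w$ a good approximation of
$\eta_A$. Every automorphism is a \emph{basic} one followed by a map
$a\mapsto uav^{-1}$, and the basic ones have a smaller growth rate
(Lemma~\ref{l_basic}).

\smallskip\noindent\emph{Step 4.} We count the pairs $(u,v)$ for each basic
automorphism (Lemma~\ref{l_ins}) and sum.
\renewcommand{\qedsymbol}{}
\end{proof}

We begin with Step 1. Let $w\neq1$, and let $H$ be the smallest free factor
containing $w$. A \emph{model} for $\Phi$ is a connected labelled graph
$\Gamma$, with a closed path $\gamma$ and an identification
$\pi_1\Gamma=H$, such that:
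\begin{itemize}
\item up to conjugacy, the labelling induces $\Phi|_H$ and $\gamma$
represents $w$;
\item $\gamma$ crosses every edge, and its label is cyclically reduced.
\end{itemize}
Then the labelling is tight and $\gamma$ reads the cyclic word $\Phi(w)$.
The \emph{shape} of the model is the pair $(\Gamma,\gamma)$, with the
labels and the identification of $\pi_1\Gamma$ forgotten.

\begin{prop}\label{p_shape}
There is $p=p(w)$ with the following property. For each $n\geq2$, all the
automorphisms with $\|\Phi(w)\|\leq n$ have models whose shapes belong to a
single set of size at most $n^p$.
\end{prop}
\begin{proof}
Fix a basis $b_1,\dots,b_j$ of $H$ and write $w=x_1\cdots x_\ell$ with
$x_i\in\{b_1^{\pm1},\dots,b_j^{\pm1}\}$. Let $y_i$ be the reduced word
$\Phi(x_1\cdots x_i)$, and write $y_\ell=zw'z^{-1}$ without cancellation,
with $w'$ cyclically reduced. Take disjoint segments labelled by the words
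$w'$, $y_1,\dots,y_\ell$, $\Phi(b_1),\dots,\Phi(b_j)$, and glue them as
follows.
\begin{enumerate}
\item Identify all the endpoints of the segments $\Phi(b_i)$, obtaining a
subdivided rose. Glue $y_1$ to $\Phi(x_1)$.
\item For $i=1,\dots,\ell-1$, write $y_i=y't$, $\Phi(x_{i+1})=t^{-1}y''$
and $y_{i+1}=y'y''$ as reduced words. Glue the two copies of $t$, then
those of $y'$ and those of $y''$.
\item Glue the two copies of $z$ in $y_\ell$, and glue $w'$ to the middle
part of $y_\ell$.
\end{enumerate}
By induction, $y_i$ is a closed path at the base vertex when its turn
comes. So gluing the copies of $t$, or of $z$, amounts to a sequence of
folds, and the other gluings merely lay a new segment along an existing
path. The quotient is therefore obtained from the rose in (1) by folds. Its
fundamental group is $H$, and its labelling induces $\Phi|_H$. The segment
$w'$ becomes a closed path $\gamma$ representing $[w]$. Let $\Gamma$ be the
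image of $\gamma$. Its fundamental group is a free factor of $H$ containing
a conjugate of $w$, so it is all of $H$. We have built a model.

Now trisect every edge of the original segments and list all the resulting
vertices, segment after segment, starting with the $3|w'|+1$ vertices of
$w'$. Each gluing is an isometry between two intervals of this list, and
there are at most $p_0=2j+3\ell+2$ gluings. The shape is determined by the
equivalence relation that they induce on the first $3|w'|+1$ points. By
Lemma~\ref{l_pair}, this relation is generated by at most $p_0$ isometries
between subintervals of $\{1,\dots,3|w'|+1\}$. There are at most
$n(2(3n+1)^3+1)^{p_0}$ possibilities.
\end{proof}

We turn to Step 2.

\begin{lemma}\label{l_long}
For each integer $K\geq1$ there is $n_0$ such that every $\Gamma\in\G$ with
$|\Gamma|>n_0$ admits, for some $d\geq0$, a sequence of $d$ folds followed
by a slide of length at least $K(d+1)$.
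\end{lemma}
\begin{proof}
Suppose that $\Gamma$ admits no such sequence. List its arcs
$\alpha_1,\alpha_2,\dots$ by increasing length, and let $G_i$ be the union
of the branch vertices and $\alpha_1,\dots,\alpha_i$. We claim that at most
$d_i$ folds, involving only edges of $G_i$, turn $G_i$ into an immersed
graph $G_i'$, where $d_i$ depends only on $i$ and $K$. For the last $i$ we
then have $G_i'=R$, so $|\Gamma|\leq k+d_i$, and the lemma follows.

We take $d_0=0$. Suppose that $G_{i-1}$ has been folded, and put
$$m_1=K(d_{i-1}+1),\qquad m_2=K(d_{i-1}+m_1+1).$$
If $|\alpha_i|\leq m_1+2m_2$, then $|G_i|\leq i(m_1+2m_2)$. Each fold
removes an edge, so the claim holds.

Otherwise, take the longest initial segment of $\alpha_i$ whose label can
be read in $G_{i-1}'$ from the origin of $\alpha_i$. It is shorter than
$m_1$, since no slide of length $m_1$ is available. Slide it. More than
$2m_2$ edges of $\alpha_i$ remain; let $G$ be the union of $G_{i-1}'$ and
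the first $m_2$ of them. The graph $G$ is immersed. Next take the longest
initial segment of the reverse of $\alpha_i$ whose label can be read in $G$
from its origin. It is shorter than $m_2$, for the same reason as before.
Slide it. This end of $\alpha_i$ is now attached at a vertex of $G$ other
than the tip of the added segment, and its letter differs from those of the
other edges there. So the image of $G_i$ is immersed, after at most
$d_{i-1}+m_1+m_2$ folds.
\end{proof}

Call $V:\G\to[0,\infty)$ a \emph{potential} if it does not increase under
folds and there is a constant $c$ such that, for all $\Gamma'\in\G$ and
$m\geq1$,
$$\sum_\Gamma\exp\big(V(\Gamma')-V(\Gamma)\big)\leq cm ,$$
where $\Gamma$ ranges over the elements of $\G$ having a slide of length
$m$ to $\Gamma'$.

\begin{prop}\label{p_sum}
Let $V$ be a potential and $\delta>0$. There is $C$ such that, for all $t$
and $n$, at most $C\exp(t+\delta n)$ graphs $\Gamma\in\G$ satisfy
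$V(\Gamma)\leq t$ and $|\Gamma|\leq n$.
\end{prop}
\begin{proof}
Choose $K$ so large that
$$\sum_{d\geq0}c_0^{\,d}\sum_{m\geq K(d+1)}cm\exp(-\delta m)\leq\tfrac12,$$
and take $n_0$ from Lemma~\ref{l_long}. Let $Z_n$ be the sum of
$\exp(-V(\Gamma)-\delta|\Gamma|)$ over the finitely many $\Gamma\in\G$ with
$|\Gamma|\leq n$. To each $\Gamma$ with $|\Gamma|>n_0$ assign the graph
$\Gamma'$ obtained by the folds and the slide of Lemma~\ref{l_long}. By
Lemma~\ref{l_fold} and the choice of $K$, the terms assigned to $\Gamma'$
add up to at most half the term of $\Gamma'$. Thus
$Z_n\leq Z_{n_0}+\frac12Z_n$, so $Z_n\leq2Z_{n_0}$ for all $n$.
\end{proof}

Propositions~\ref{p_shape} and~\ref{p_sum} combine as follows. If $H=F$,
models belong to $\G$. The class $[\Phi(w)]$ is determined by a shape and a
labelling of it, and each element of $\G$ accounts for at most $(6k)!$
labellings of a given shape. Hence we have:

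\begin{cor}\label{c_count}
Let $w$ lie in no proper free factor, and let $V$ be a potential. The
automorphisms with $\|\Phi(w)\|\leq n$ whose models all satisfy
$V(\Gamma)\leq t$ produce at most $\exp(t+o(n))$ classes $[\Phi(w)]$.
\end{cor}

To find potentials, we describe how a slide $\Gamma\to\Gamma'$ of length
$m$ is undone. In $\Gamma'$ the edge $e$ issues from a branch vertex $x$,
so there are at most $6k$ choices for it. Let $Y$ be the component of
$\Gamma'\setminus e$ containing $x$. It is also a subgraph of $\Gamma$, and
it contains $\beta$. Only the terminal vertex of $e$ can have degree one in
$Y$. Thus $Y$ consists of a graph $Y_0$ with no vertex of degree one and at
most one hanging segment. The rank of $Y_0$ is at most $r(e)$, so its
degrees are at most $2r(e)$.

Let $\beta_0$ be the part of the reverse of $\beta$ which lies in $Y_0$. It
is a reduced path of some length $l\leq m$, starting at the point of $Y_0$
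nearest to $x$. If $l\geq1$, then $e$ and $\beta_0$ determine $\beta$, and
hence $\Gamma$. If $l=0$, there are at most two possibilities for $\beta$.
Therefore a non-negative function $V$ which does not increase under folds
is a potential provided that
\begin{equation}\label{e_crit}
\sum_{|\beta_0|=l}\exp\big(V(\Gamma')-V(\Gamma)\big)\leq c(k)
\quad\text{for all $\Gamma'$, $m$, $e$ and $1\leq l\leq m$.}
\end{equation}

\begin{lemma}\label{l_P}
The function $P(\Gamma)=\sum_e\theta(e)$, summed over the unoriented edges
of $\Gamma$, is a potential.
\end{lemma}
\begin{proof}
By Lemma~\ref{l_fold} and \eqref{e_tri}, $P$ does not increase under folds.
Consider a slide. Put $r=r(e)$, and let $j$ be the number of distinct
unoriented edges crossed by $\beta$. The slide deletes $m$ edges of weight
$\theta(e)$. By \eqref{e_tri}, it raises the weight of each edge of $\beta$
by at most $\theta(e)$, and it changes no other weight. So
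$$P(\Gamma)-P(\Gamma')\geq(m-j)\log(2r-1).$$
Let $b(\beta_0)$ be the number of steps of $\beta_0$ that start at a branch
vertex of $\Gamma'$. Among the $j$ steps in which the reverse of $\beta$
crosses an edge for the first time, at most $6k$ start at a branch vertex.
Hence $b(\beta_0)\leq m-j+6k$, and
$$\exp\big(P(\Gamma')-P(\Gamma)\big)\leq(2k)^{6k}(2r-1)^{-b(\beta_0)}.$$
A non-trivial reduced path in $Y_0$ has at most $2r-1$ continuations if it
ends at a branch vertex of $\Gamma'$, and at most one otherwise. By
induction on $l$, we get
$\sum_{|\beta_0|=l}(2r-1)^{-b(\beta_0)}\leq2k$, which proves
\eqref{e_crit}.
\end{proof}

The potential $P$ suffices for exponential rates. For Theorem~\ref{tA} we
need a second one, which records that the rate $q$ is reached only by
slides around a rose of rank $k-1$. \emph{For the rest of this section,
$k\geq3$.} Put $q_0=\sqrt{q^2-1}$.

A \emph{subrose} is a set of $k-1$ loops, its \emph{petals}, at one vertex.
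A graph in $\G$ other than $R$ has at most one subrose. The petals carry
distinct generators, so a subrose survives every fold. A fold is
\emph{free} if one of its two edges is a petal. A sequence of folds from
$\Gamma$ to $R$ is \emph{full} if each of the $k-1$ petals takes part in a
free fold. Let $\phi(\Gamma)$ be the largest number of free folds in a full
sequence, with $\phi(\Gamma)=0$ if there is no full sequence.

\begin{lemma}\label{l_Q}
The function $Q(\Gamma)=|\Gamma|\log q_0+\phi(\Gamma)\log(q/q_0)$ is a
potential.
\end{lemma}
\begin{proof}
A full sequence remains full when folds are placed in front of it. So
$\phi$ and $Q$ do not increase under folds, and every term in
\eqref{e_crit} is at most $q_0^{-m}\leq q_0^{-l}$.

Suppose first that $Y_0$ is not a subrose. Then a non-trivial reduced path
in $Y_0$ has at most $q(q-1)+1\leq q_0^2$ continuations by two edges. This
is clear if it ends at a vertex of degree less than $2k-2$. If it ends at a
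vertex of degree $2k-2$, then $Y_0$ is a properly subdivided rose, and one
of the $q$ possible next edges leads to a vertex of degree two. So there
are $O(q_0^l)$ paths $\beta_0$, and \eqref{e_crit} holds.

Suppose now that $Y_0$ is a subrose. The number of paths $\beta_0$ that
miss a petal is $O((q-2)^l)$, which is $O(q_0^l)$. If $\beta_0$ crosses
every petal, the slide contains $l$ free folds and involves all petals, so
$\phi(\Gamma)\geq\phi(\Gamma')+l$. The corresponding term is at most
$q^{-l}$, and there are at most $2q^l$ such paths.
\end{proof}

For Step 3, fix $0<\eps<1/3$ so small that
$$\sigma:=\frac{1+\eps}{1-\eps}\cdot\frac{3\log q_0+5\log q}{8\log q}<1 .$$
A \emph{gap} at $a\in\Sigma$ is a reduced word $a^{\pm1}ga^{\pm1}$, with
independent signs and $g\in F_a$. Give a gap $y$ the weight
$\omega_y=k\eta_A(y)$. The weights of the gaps at $a$ add up to one. Fix
$w$ and $\lambda$ as in Lemma~\ref{l_app}, for $\eta_A$ and $\eps$. Call a
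gap $y$ \emph{missing} if $\eta_w(y)=0$. We take $\lambda\eta_w$ so close
to $\eta_A$ that the missing gaps at each $a$ have total weight at most
$1/10$.

An \emph{insertion} at $a$ is an automorphism $\tau$ which fixes $F_a$
pointwise and sends $a$ to $uav^{-1}$, with $u,v\in F_a$. It preserves
$\|\cdot\|_{S_a}$. We say that $a$ is \emph{standard for $\Phi$} if there
is $b\in\Sigma$ with $\|\Phi(g)\|_{S_a}=\|g\|_{S_b}$ for all $g$. A
factorisation $\Phi=\tau\Phi_0$, with $\tau$ an insertion at $a$, is
\emph{clean at $a$} if $a$ is standard for $\Phi$ (equivalently, for
$\Phi_0$) and substituting $uav^{-1}$ for $a$ in the cyclic word
$\Phi_0(w)$ causes no cancellation.

\begin{defi}[Basic automorphisms]
An automorphism is \emph{basic} if it has no standard generator, or if it
has a standard generator at which its only clean factorisation is the one
with $\tau=\mathrm{id}$.
\end{defi}

This depends only on the outer class. If $a$ is standard for $\Phi$, choose
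a clean factorisation $\tau\Phi_0$ at $a$ with $\|\Phi_0(w)\|$ minimal. Two
successive substitutions without cancellation compose to one without
cancellation, so $\Phi_0$ is basic. Thus every automorphism is basic or has
a clean factorisation with $\Phi_0$ basic.

\begin{lemma}\label{l_basic}
The sum of $q^{-kL(\Phi)}$ over the basic outer classes is finite.
\end{lemma}
\begin{proof}
Let $\Phi$ be basic with $L(\Phi)\leq M$, and let $(\Gamma,\gamma)$ be a
model for it. Put $n=(1+\eps)M/\lambda$ and $s=(1-\eps)/(k\lambda)$. By
Lemmas~\ref{l_app} and~\ref{l_gap}, we have $\|\Phi(w)\|\leq n$ and
$$s\leq\|w\|_S<2s\ \text{ for $S$ standard},\qquad
\|w\|_S\geq\tfrac85s\ \text{ otherwise}.$$
In particular $|\Gamma|\leq n/s$.

Consider a full sequence of folds from $\Gamma$ to $R$. In each graph of
the sequence the image of $\gamma$ is immersed, so it crosses each edge $e$
exactly $\|w\|_{S_e}$ times. We claim that if a free fold identifies a
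petal with an edge $e$, then $S_e$ is not standard.

Suppose that it is. The part of the graph outside the subrose is either a
single closed arc, or a circle joined to the subrose by a separating arc.
The edge $e$ meets the subrose and does not separate, so we are in the
first case. The arc has at least two edges, since the graph is not $R$. Let
$a$ be the generator carried by no petal. By \eqref{e_basis}, the arc is
labelled $uav^{-1}$ with $u,v\in F_a$ not both trivial. So the graph is a
subdivision of $R$, and its labelling is a non-trivial insertion $\tau$ at
$a$. We have $\|\Phi(g)\|_{S_a}=\|g\|_{S_e}$ for all $g$, and the label of
$\gamma$ is cyclically reduced. Hence $\Phi=\tau(\tau^{-1}\Phi)$ is clean
at $a$. Since $\Phi$ is basic, it must have another standard generator
$a'\neq a$. But $a'$ labels a petal, and the sequence is full, so at some
stage two distinct edges carry $a'$. This gives
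$\|\Phi(w)\|_{S_{a'}}\geq2s$, which is impossible when $a'$ is standard.
The claim is proved.

Once a subrose has appeared, each free fold therefore lowers the number of
steps of $\gamma$ outside it by at least $\frac85s$. The other folds do not
change that number. Thus $\phi(\Gamma)\leq\frac58n/s$, and
$$Q(\Gamma)\leq\frac ns\cdot\frac{3\log q_0+5\log q}{8}=\sigma kM\log q .$$
By Corollary~\ref{c_count} and the finiteness of the stabiliser of $[w]$,
at most $q^{\sigma kM+o(M)}$ basic classes have length at most $M$. Since
$\sigma<1$, the series converges.
\end{proof}

It remains to carry out Step 4. Let $a$ be standard for $\Phi_0$, with
corresponding generator $b$. Up to an inner automorphism we have
$\Phi_0(F_b)=F_a$ and, by \eqref{e_basis},
$\Phi_0(b)\in F_aa^{\pm1}F_a$. So for each gap $y$ at $b$, the reduced word
$\Phi_0(y)$ contains exactly one gap $y^*$ at $a$. Moreover, $y\mapsto y^*$
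takes the gaps of any cyclic word $g$ to those of $\Phi_0(g)$. For the
insertion $\tau:a\mapsto uav^{-1}$, let $D_y=D_y(u,v)$ be the number of
letters that cancel when $\tau$ is applied to $y^*$. No letter $a^{\pm1}$
cancels, and $D_y=D_{y^{-1}}$. Hence
$$\|\tau\Phi_0(g)\|=\|\Phi_0(g)\|+(|u|+|v|)\,\|g\|_{S_b}
-\sum_y\eta_g(y)D_y .$$
Let multiples of $\eta_g$ tend to $\eta_A$. The masses of the gaps converge
one by one, and their total converges to $1/k=\sum_y\eta_A(y)$, so they
converge in $\ell^1$. Since $0\leq D_y\leq4(|u|+|v|)$, we may pass to the
limit:
\begin{equation}\label{e_len}
kL(\tau\Phi_0)=kL(\Phi_0)+|u|+|v|-\sum_y\omega_yD_y .
\end{equation}

\begin{lemma}\label{l_ins}
There is $C=C(k)$ such that, for all $\Phi_0$, $a$ and $M\geq1$, at most
$CMq^{kM-kL(\Phi_0)}$ insertions $\tau$ make $\tau\Phi_0$ a clean
factorisation at $a$ with $L(\tau\Phi_0)\leq M$.
\end{lemma}
\begin{proof}
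Put $t=kM-kL(\Phi_0)$ and $D=\sum_{y\text{ missing}}\omega_yD_y$. In a
clean factorisation, $D_y=0$ unless $y$ is missing. By \eqref{e_len}, the
pairs to be counted satisfy $D\geq|u|+|v|-t$.

Fix $|u|$ and $|v|$, with sum $l$, and choose $(u,v)$ uniformly among the
at most $4q^l$ pairs with these lengths. The numbers $10\omega_y$, for $y$
missing, add up to at most one. By convexity,
$$q^{2D}\leq1+\sum_{y\text{ missing}}10\,\omega_y\,q^{D_y/5}.$$
By Lemma~\ref{l_tail}, the expectation of the right-hand side is at most a
constant $C_1(k)$. Markov's inequality now bounds the number of insertions
by
$$4\sum_{l\geq0}(l+1)\,q^l\min\{1,C_1q^{2(t-l)}\}
\leq C_2(k)\,(1+\max\{t,0\})\,q^t .$$
As $t\leq kM$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tA}]
Sum the bound of Lemma~\ref{l_ins} over $a\in\Sigma$ and over the basic
classes $[\Phi_0]$, and add the basic classes of length at most $M$. We
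obtain
$$N(M)\leq(kCM+1)\,q^{kM}\sum_{[\Phi_0]\text{ basic}}q^{-kL(\Phi_0)},$$
and the series is finite by Lemma~\ref{l_basic}.

For the lower bound, \eqref{e_len} with $\Phi_0=\mathrm{id}$ gives
$L(\tau)\leq1+(|u|+|v|)/k$. For $l=\lfloor k(M-1)\rfloor$ there are at
least $(l+1)q^l$ pairs $(u,v)$ with $|u|+|v|=l$. They give distinct outer
classes, because $F_a$ has trivial centraliser.
\end{proof}

\section{Generalisations}\label{s5}

We now allow any $k\geq2$, and replace the uniform current by a conjugacy
class or a filling current.

\begin{proof}[Proof of Theorem~\ref{tC}]
For the upper bound, let $\|\Phi(w)\|\leq n$ and let $(\Gamma,\gamma)$ be a
model for $\Phi$. Suppose first that $H=F$. Since $\gamma$ crosses every
edge, each $\|w\|_{S_e}$ is positive, and
$$P(\Gamma)=\sum_e\theta(S_e)\leq h(w)\sum_e\|w\|_{S_e}\leq h(w)\,n .$$
Lemma~\ref{l_P} and Corollary~\ref{c_count} give
$N_w(n)\leq\exp(h(w)n+o(n))$.

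Suppose now that $H$ has rank $j<k$. Given an edge $e$ of $\Gamma$, attach
$k-j$ new edges to $\Gamma$, one of them joining the endpoints of $e$. The
identification $\pi_1\Gamma=H$ extends to an identification of the new
fundamental group with $F$, and $e$ does not separate the new graph. So
$\gamma$ crosses $e$ at least $\mu(w)$ times, and
$|\Gamma|\leq n/\mu(w)$. By Lemma~\ref{l_compl}, the labelling of $\Gamma$
comes from a graph $\Gamma^+\in\G$ with at most $n/\mu(w)+k$ edges. For
each shape there are only polynomially many choices for the unlabelled
graph $\Gamma^+$ and the map $\Gamma\to\Gamma^+$. Since
$P(\Gamma^+)\leq|\Gamma^+|\log q$, Propositions~\ref{p_shape}
and~\ref{p_sum} give
\begin{equation}\label{e_simple}
N_w(n)\leq q^{\,n/\mu(w)}\exp(o(n)).
\end{equation}
This suffices, because $\log q/\mu(w)\leq h(w)$.

The lower bound is due to Olive \cite[Section~4]{Oli}; we give a short
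proof. Let $\|w\|_S>0$, and let $B$ be a vertex group of $S$ of rank
$r=r(S)$. After changing $w$ within its orbit, we may assume that the
decomposition $B*B'$ or $B*\langle t\rangle$ comes from a partition of
$\Sigma$. For $x\in B$, let $\Phi_x$ fix $B$ pointwise and conjugate $B'$
by $x$, or send $t$ to $tx$, respectively. Then
$$\|\Phi_x(w)\|\leq\|w\|+|x|\,\|w\|_S .$$
The letters of the cyclic word $\Phi_x(w)$ outside $B$ do not depend on
$x$, and they cut it into boundedly many syllables in $B$, possibly empty.
One of these syllables is $(x^{\pm1}g)^{\pm1}$, or $x^{\pm1}gx^{\mp1}$ with
$g\neq1$, where $g$ and the signs do not depend on $x$. Centralisers are
cyclic, so each cyclic word arises from $O(m)$ elements $x$ with
$|x|\leq m$. There are at least $(2r-1)^m$ such elements in $B$. Hence
$\liminf\frac1n\log N_w(n)\geq\theta(S)/\|w\|_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tB}]
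Given $\eps$, take $w$ and $\lambda$ from Lemma~\ref{l_app}, and let $c$ be
the order of the stabiliser of $[w]$. Applying that lemma to the trees
$T_\Phi$ gives
$$N_w\big((1-\eps)M/\lambda\big)\leq N_\eta(M)\leq
c\,N_w\big((1+\eps)M/\lambda\big).$$
Applying it to splittings gives
$(1-\eps)h(w)/\lambda\leq h(\eta)\leq(1+\eps)h(w)/\lambda$. Now use
Theorem~\ref{tC} and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cD}]
(a) If $\|w\|_S=1$, then $S$ is non-separating and $w$ is conjugate into
$t^{\pm1}B$, so $w$ is primitive. Thus a non-primitive $w$ has
$h(w)\leq\frac12\log q$. A conjugacy class of cyclic length $l$ contains
$O(l(2k-1)^{(n-l)/2})$ elements of length at most $n$. Summing over the
orbit with Theorem~\ref{tC} gives the upper bound. The conjugates of $w$
give the lower bound.

(b) The first assertion follows from \eqref{e_simple} and
Theorem~\ref{tC}. For random $w$, the law of large numbers shows that
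$\eta_w/\|w\|$ tends to $\eta_A$ in probability. By Lemmas~\ref{l_app}
and~\ref{l_gap}, with probability tending to one, the minimum of $\|w\|_S$
is positive and is attained at a standard splitting. Standard splittings
also maximise $\theta$.
\end{proof}

\appendix
\section{}\label{app}

We collect here three elementary lemmas used above. A \emph{pairing} is an
isometry between two intervals of integers. The first lemma uses the
trimming, transmission and truncation moves of \cite{AHT}.

\begin{lemma}\label{l_pair}
If an equivalence relation on $\{1,\dots,N\}$ is generated by $p$ pairings,
then its restriction to $\{1,\dots,n\}$, for $n\leq N$, is generated by at
most $p$ pairings.
\end{lemma}
\begin{proof}
It suffices to treat $n=N-1$. A pairing whose domain and range both contain
$N$ is the identity or the reflection of an interval. Discard it in the
first case. In the second, restrict it to the points strictly to the left
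of the centre. After inverting some pairings, we may thus assume that no
domain contains $N$.

If some range contains $N$, let $g$ be a pairing with the longest such
range. Replace every other pairing $g'$ whose range contains $N$ by
$g^{-1}g'$. The relation is unchanged, and $N$ is now paired only with
$g^{-1}(N)$. Removing this pair from $g$ leaves pairings which generate the
restricted relation.
\end{proof}

The next lemma is a form of Puder's description of free factors by
identifications of vertices \cite{Pud}.

\begin{lemma}\label{l_compl}
Let $\Gamma$ be a connected graph with a tight labelling which maps
$\pi_1\Gamma$ isomorphically onto a free factor of $F$. Then $\Gamma$ can
be turned into an element of $\G$ by at most $k$ operations, each of which
identifies two vertices or attaches a labelled loop.
\end{lemma}
\begin{proof}
Let $j$ be the rank of $\Gamma$. Attach $k-j$ closed arcs labelled by a
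basis of a complementary free factor, so that the labelling becomes a
homotopy equivalence, and fold the result to $R$. At each step the image of
$\Gamma$ is unchanged, is folded, or has two vertices identified. The folds
are homotopy equivalences. So if the last case occurs $i$ times, the final
image is a rose $R'\subset R$ of rank $j+i$.

Make these $i$ identifications in $\Gamma$ at the outset, using any
preimages of the vertices concerned. The resulting graph has rank at most
$j+i$, and it maps to $R'$ by folds. Attach the $k-j-i$ loops of $R$ that
are not in $R'$. The labelling is now tight and $\pi_1$-surjective, and the
rank is at most $k$. Since free groups are Hopfian, it is a homotopy
equivalence.
\end{proof}

\begin{lemma}\label{l_tail}
Let $k\geq3$, and let $u,v$ be independent and uniformly distributed among
the reduced words of two given lengths in $F_a$. Let $D$ be the number of
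letters that cancel when $a\mapsto uav^{-1}$ is applied to a given gap at
$a$. Then $\Pr(D\geq4t)\leq2q^{-t}$ for all integers $t\geq0$. In
particular, the expectation of $q^{D/5}$ is bounded in terms of $k$ alone.
\end{lemma}
\begin{proof}
Each of $u$ and $v$ begins with a prescribed word of length $t$ with
probability at most $q^{-t}$. Up to exchanging $u$ and $v$, the
cancellation takes place in a product $v^{-1}gu$, or in a product
$u^{-1}gu$ with $g\neq1$. Write $(x|x')$ for the length of the common
prefix of $x$ and $x'$.

In the first case $D=2(g^{-1}|u)+2(v|gu)$. Each of the two prefixes has
length at least $t$ with probability at most $q^{-t}$; for the second,
condition on $u$.

In the second case, let $\rho(x)$ be the distance from $x$ to the axis of
$g$ in the Cayley graph, so that $|x^{-1}gx|=\|g\|+2\rho(x)$. Then
$D=2(|u|+\rho(1)-\rho(u))$. Let $i$ be the larger of $(u|g^{+\infty})$ and
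$(u|g^{-\infty})$. We have $\rho(u)\geq(|u|-i)+(\rho(1)-i)$, so $D\leq4i$.
Finally, $i\geq t$ with probability at most $2q^{-t}$.
\end{proof}

\end{document}
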